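\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\erf}{\operatorname{erf}}
\newcommand{\Hel}{\operatorname{Hel}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\step}[1]{\smallskip\noindent\textsc{Step}~#1.}

\title[Relaxation and cutoff profile of Glauber dynamics]{Sharp relaxation asymptotics and the cutoff profile of the stochastic Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We apply the Ornstein--Zernike method in the time direction of the heat-bath dynamics of the Ising model. The results hold in every dimension, at all temperatures and fields outside the closed coexistence line. We first obtain exact asymptotics for the relaxation of the magnetization and for the space-time two-point function. We then determine the cutoff profile on the torus of side $n$: at time $\frac{d}{2\lambda}\log n+s$, where $\lambda$ is the infinite-volume spectral gap, the worst-case total variation distance to equilibrium converges to $\erf(\kappa e^{-\lambda s})$. A similar formula holds for every initial configuration. Finally, we restate the underlying spectral result in the language of quasi-particles.
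\end{abstract}

\maketitle

\section{Introduction}

Away from phase transitions, influence between distant regions of a spin system travels along a thin random path. Campanino, Ioffe and Velenik \cite{CIV03,CIV04} turned this picture into a non-perturbative method. One proves that the parts of the path which carry memory decay strictly faster than the path itself, encodes the path by a Ruelle operator, and reads off exact asymptotics from the leading eigenvalue. We refer to \cite{OV} for a survey of the equilibrium theory, and to \cite{AK} for a recent development. Here we use this scheme for a question about Markov chains: what is the exact shape of the transition to equilibrium of Glauber dynamics?

\bigskip
\noindent\textbf{Heat-bath dynamics.} Let $d\geq1$, $\beta>0$, $h\in\mathbb{R}$ and $\Omega=\{-1,1\}^{\Z^d}$. We write $\sigma_x(\eta)=\eta_x$. Each site $x$ is updated at rate one, and its new spin is $+1$ with probability
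\[
p_x(\eta)=\tfrac12+\tfrac12\tanh\Bigl(\beta\sum_{y\sim x}\eta_y+h\Bigr).
\]
Let $P_t$ be the corresponding semigroup. Throughout the paper we assume that
\begin{equation}\label{eq:regime}
h\neq0\qquad\text{or}\qquad\beta<\beta_{\mathrm c}(d).
\end{equation}
There is then a unique Gibbs measure $\mu$, and it is reversible. The quantities of interest are
\[
M^\eta_t(x)=P_t\sigma_x(\eta)-\mu(\sigma_0),\qquad S_t(x)=\Cov_\mu(P_t\sigma_0,\sigma_x).
\]
The two constant configurations are denoted by $+$ and $-$.

\medskip
\noindent\textbf{Mixing on the torus.} Let $\mu_n$ be the Ising measure on $\T_n=(\Z/n\Z)^d$, and let $\nu^\eta_{n,t}$ be the law at time $t$ of the dynamics on $\T_n$ started from $\eta$. Configurations on $\T_n$ are identified with periodic elements of $\Omega$. Set
\[
\mathrm d_n(t)=\max_\eta\|\nu^\eta_{n,t}-\mu_n\|_{\TV}.
\]
Lubetzky and Sly \cite{LS13} proved that, under strong spatial mixing, $\mathrm d_n$ drops from $1$ to $0$ at time $\frac d{2\lambda}\log n\,(1+o(1))$, within a window of size $O(\log\log n)$. For $h=0$ and all $\beta<\beta_{\mathrm c}$, they later obtained a window of size $O(1)$ around the time at which the magnetization equals $n^{-d/2}$ \cite{LS16}. These results leave open whether $\mathrm d_n$ has a limit inside the window. They also do not give the position of the window up to a constant, since this requires the prefactor in the decay of the magnetization.

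\bigskip
We begin with the prefactors. The exponential rates in the next theorem were studied by Holley \cite{Ho}. Information of the present precision comes from Glauber's solution \cite{Gl} when $d=1$ and $h=0$, and from the perturbative spectral analysis of Minlos \cite{Mi} when $\beta$ is small.

\begin{thm}\label{thm:relax}
Assume \eqref{eq:regime}, and let $\lambda$ be the spectral gap of the dynamics in $L^2(\mu)$. There exist positive constants $a_+,a_-,\alpha,\varkappa,\varepsilon$ such that, as $t\to\infty$,
\[
M^\pm_t(0)=\pm a_\pm e^{-\lambda t}\bigl(1+O(e^{-\varepsilon t})\bigr),\qquad
\sum_xS_t(x)=\alpha e^{-\lambda t}\bigl(1+O(e^{-\varepsilon t})\bigr),
\]
and, uniformly in $x\in\Z^d$,
\[
S_t(x)=\frac{\alpha\,e^{-\lambda t}}{(2\pi\varkappa t)^{d/2}}\Bigl(e^{-|x|_2^2/(2\varkappa t)}+o(1)\Bigr).
\]
\end{thm}

Our main result identifies the cutoff profile. Let $\erf(z)=\frac2{\sqrt\pi}\int_0^ze^{-y^2}dy$ and
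\[
t_n=\frac d{2\lambda}\log n .
\]

\begin{thm}\label{thm:profile}
Assume \eqref{eq:regime}. Then, for every $s\in\mathbb{R}$,
\[
\lim_{n\to\infty}\mathrm d_n(t_n+s)=\erf\bigl(\kappa e^{-\lambda s}\bigr),
\qquad\text{where }\kappa=\frac{\max(a_+,a_-)}{\sqrt{8\alpha}} .
\]
\end{thm}

To our knowledge, the profile was not known for any $\beta>0$ in dimension $d\geq2$. For $d\geq3$, large $\beta$ and small $h\neq0$, strong spatial mixing is not available (see \cite{Ma}), and we know of no earlier proof of cutoff itself. We make no claim on the line $h=0$, $\beta\geq\beta_{\mathrm c}$.

Theorem~\ref{thm:profile} follows from a formula which is valid for all initial configurations.

\begin{thm}\label{thm:every}
Assume \eqref{eq:regime}, and let $t=t(n)$ satisfy $t/t_n\to1$. Then, uniformly in $\eta\in\{-1,1\}^{\T_n}$,
\[
\|\nu^\eta_{n,t}-\mu_n\|_{\TV}=\erf\biggl(\Bigl(\frac1{8\alpha}\sum_{x\in\T_n}M^\eta_t(x)^2\Bigr)^{1/2}\biggr)+o(1).
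\]
\end{thm}

\begin{rem}\label{rem:typical}
A typical configuration is forgotten earlier than the worst one, by a time of order $\log\log n$. Namely, if $\eta$ is sampled from $\mu_n$ and $t=t_n-\frac d{4\lambda}\log(4\pi\varkappa t_n)+s$, then $\|\nu^\eta_{n,t}-\mu_n\|_{\TV}\to\erf(e^{-\lambda s}/\sqrt8)$ in probability.
\end{rem}

Apart from reversibility, the proofs rest on the following features of the dynamics.
\begin{itemize}
\item \textbf{Monotonicity:} $p_x$ is an increasing function of the neighbouring spins.
\item \textbf{Finite energy:} $p_x$ is bounded away from $0$ and $1$.
\item \textbf{Exponential ergodicity:} there exist $C,c>0$ such that
\begin{equation}\label{eq:ergodic}
m_t:=\tfrac12\bigl(P_t\sigma_0(+)-P_t\sigma_0(-)\bigr)\leq Ce^{-ct}.
\end{equation}
\end{itemize}
Only the last one is deep. Martinelli and Olivieri \cite{MO} proved \eqref{eq:ergodic} under weak mixing, that is, whenever the magnetizations at the centre of a box with $+$ and with $-$ boundary conditions differ by an amount exponentially small in its side. Weak mixing holds in the whole region \eqref{eq:regime}. This is proved by Ott \cite{Ott}, the case $h=0$ resting on \cite{ABF}.

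\subsection*{Road-map}
In Section~\ref{sec:paths} we express the response to a spin flip through a Ruelle operator, and prove the separation of masses. Section~\ref{sec:time} contains the spectral analysis of this operator, the proof of Theorem~\ref{thm:relax}, and a first-order expansion of the local law at time $t$. In Section~\ref{sec:distance} we pass from this expansion to the whole torus, and prove Theorems~\ref{thm:every} and~\ref{thm:profile}. The short Section~\ref{sec:particles} describes the link with the quasi-particle picture.

\section{Random path representation of the response}\label{sec:paths}

We write $|x|$ for the supremum norm and $B(x,L)$ for the corresponding ball. The positive constants $C,c,\varepsilon$ depend on $d,\beta,h$, and may change from line to line.

\subsection*{Backward paths}
Attach to every site a rate-one Poisson clock whose rings carry independent uniform marks. At a ring of $x$, the spin becomes $+1$ if and only if the mark is at most $p_x$. This defines all the processes $X^\eta_t$ simultaneously, and $X^\eta_t$ is increasing in $\eta$.

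Fix $t$. A site $x$ is \emph{active} if $X^+_t(x)\neq X^-_t(x)$, which happens with probability $m_t$. A \emph{backward path} of length $r\geq0$ from $x$ is a nearest-neighbour path $x=x_0,\dots,x_r$ such that $x_0,\dots,x_{r-1}$ ring at strictly decreasing times in $(0,t)$. Let $r_x$ be the maximal length of such a path. A first moment bound gives
\begin{equation}\label{eq:speed}
\PP(r_x\geq r)\leq\frac{(2dt)^r}{r!},\quad\text{which is at most $e^{-r}$ if $r\geq15dt$.}
\end{equation}
Let $K(x)$ be the set of endpoints of backward paths from $x$ if $x$ is active, and let $K(x)=\emptyset$ otherwise. Then $X^\eta_t(x)$ depends on $\eta$ only through its restriction to $K(x)$. The events $\{r_x<R\}$ and $\{x\text{ active},\,r_x<R\}$ are determined by the marked clocks in $B(x,R)$.

Let $\eta^{x,\pm}$ be $\eta$ with the spin at $x$ set to $\pm1$. Put
\[
\nabla_xf(\eta)=f(\eta^{x,+})-f(\eta^{x,-}),\qquad\delta_xf=\|\nabla_xf\|_\infty,\qquad|f|_1=\sum_x(1+|x|)\,\delta_xf .
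\]
Let $\F$ be the Banach space of continuous complex functions on $\Omega$ for which $\|f\|=\|f\|_\infty+|f|_1$ is finite. Its unit ball is equicontinuous, and hence relatively compact in $C(\Omega)$.

Set $\gamma_t(x)=\frac12\delta_0P_t\sigma_x$ and $\Gamma_t=\sum_x\gamma_t(x)$. By monotonicity, $\gamma_t(x)$ is the largest probability, over initial configurations, that a flip at the origin causes a disagreement at $x$ at time $t$. Therefore
\begin{equation}\label{eq:lip}
\delta_yP_tf\leq\sum_x\gamma_t(x-y)\,\delta_xf ,
\end{equation}
and $\Gamma_{t+u}\leq\Gamma_t\Gamma_u$. We \emph{define} $\lambda=-\lim t^{-1}\log\Gamma_t$, and identify it with the spectral gap later. We have $m_t\leq\Gamma_t$, $\gamma_t(0)\geq e^{-t}$ and $\gamma_t(x)\leq\min\{m_t,\PP(r_x\geq|x|)\}$. By \eqref{eq:ergodic} and \eqref{eq:speed}, it follows that $0<\lambda\leq1$, that $\gamma_t(x)\leq Ce^{-c(t+|x|)}$, and that
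\begin{equation}\label{eq:rates}
\max_x\gamma_t(x),\quad m_t,\quad\Gamma_t,\quad\sum_x(1+|x|)\gamma_t(x)\qquad\text{are all }e^{-\lambda t+o(t)}.
\end{equation}
In particular, $|P_tf|_1\leq e^{-\lambda t+o(t)}|f|_1$.

\subsection*{The Ruelle operator}
Let $\tau_x$ be the shift of functions, with $\tau_x\sigma_0=\sigma_x$. For $f\in\F$ and $k\in[-\pi,\pi]^d$, define
\[
D_kf=\sum_xe^{ik\cdot x}\,\tau_{-x}\nabla_xf=\sum_xe^{ik\cdot x}\,\nabla_0\tau_{-x}f .
\]
Then $D_k\sigma_0=2$ and $D_k\tau_yf=e^{ik\cdot y}D_kf$. If $f$ depends only on the spins in $B(0,L)$, $L\geq1$, then $\|D_kf\|\leq CL^{2d+1}\|f\|_\infty$.

Given $\eta$, let $\overline X\geq\underline X$ be the configurations at time $t$ obtained from $\eta^{0,+}$ and $\eta^{0,-}$. They differ on a finite set $\mathcal D$. Let $\xi_y$ agree with $\overline X$ at the sites which precede $y$ lexicographically, and with $\underline X$ elsewhere. Define
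\[
\cL_{t,k}\varphi(\eta)=\E\sum_{y\in\mathcal D}e^{-ik\cdot y}\,\tau_y\varphi(\xi_y).
\]
One application of $\cL_{t,k}$ is one step of a path of disagreements. It records the displacement $y$, together with the environment seen from the new position. Its norm on $C(\Omega)$ is at most $\Gamma_t$. Apply the identity $g(\overline X)-g(\underline X)=\sum_{y\in\mathcal D}\nabla_yg(\xi_y)$ to $g=\tau_{-x}f$, multiply by $e^{ik\cdot x}$ and sum over $x$. This gives
\begin{equation}\label{eq:intertwine}
D_kP_tf=\cL_{t,k}D_kf .
\end{equation}

The path can only remember a distant part of its environment if a second disagreement survives there, which doubles the exponential cost. This is our version of the separation of masses of \cite{CIV03,CIV04}.

\begin{lem}\label{lem:gap}
For every $t$, the map $k\mapsto\cL_{t,k}$ extends to an entire family of bounded operators on $\F$. There exist $T>0$ and $C<\infty$ such that, for all real $k$ and all $\varphi\in\F$,
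\begin{equation}\label{eq:LY}
|\cL_{T,k}\varphi|_1\leq e^{-3\lambda T/2}|\varphi|_1+C\|\varphi\|_\infty .
\end{equation}
\end{lem}

\begin{proof}
Write $\cL_{t,k}=\sum_ye^{-ik\cdot y}\cL^y$, and flip $\eta$ at a site $x$. The indicator of $\{y\in\mathcal D\}$ vanishes unless $0\in K(y)$, and it can change only if $x\in K(y)$. The configuration $\xi_y$ can change only at sites $z$ with $x\in K(z)$. Hence
\[
\delta_x\cL^y\varphi\leq\|\varphi\|_\infty\PP\bigl(0,x\in K(y)\bigr)+\sum_w\delta_w\varphi\;\PP\bigl(0\in K(y),\,x\in K(y+w)\bigr).
\]
Let $Y_w=\sum_{v\in K(w)}(1+|v-w|)$. We multiply by $1+|x|$, translate the events by $-y$, and sum over $x$ and $y$. Since $1+|v-u|\leq(1+|w|)(1+|u|)(1+|v-w|)$, we obtain
\begin{equation}\label{eq:LYpre}
|\cL_{t,k}\varphi|_1\leq\|\varphi\|_\infty\,\E Y_0^2+\sum_w(1+|w|)\,\delta_w\varphi\;\E[Y_0Y_w].
\end{equation}
By \eqref{eq:speed}, $r_0$ has all exponential moments. The same computation thus shows that $\sum_ye^{b|y|}\|\cL^y\|<\infty$ for every $b$, which proves the first claim.

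Now take $t=T$ and $R=\lceil15dT\rceil$. Split $Y_w=Y_w'+Y_w''$ according to whether $r_w<R$ or $r_w\geq R$. The variable $Y'_w$ is at most $CR^{d+1}$, vanishes unless $w$ is active, and is determined by the clocks in $B(w,R)$. By \eqref{eq:speed}, the $L^2$ norm of $Y''_w$ is at most $CR^{d+1}e^{-R/2}$. For $|w|>2R$, independence therefore gives
\[
\E[Y_0Y_w]\leq CR^{2d+2}\bigl(m_T^2+e^{-R/2}\bigr).
\]
By \eqref{eq:rates} and $\lambda\leq1$, this is at most $e^{-3\lambda T/2}$ for large $T$. The finitely many terms of \eqref{eq:LYpre} with $|w|\leq2R$ add up to at most a constant times $\|\varphi\|_\infty$.
\end{proof}

From now on $T$ is fixed as in Lemma~\ref{lem:gap}, and $\cL_k=\cL_{T,k}$.

\begin{lem}\label{lem:irred}
For every $L\geq1$ there exists $c_L>0$ with the following property. For all $\eta,\zeta\in\Omega$ and $y\in\{0,e_1,\dots,e_d\}$, with probability at least $c_L$ one has, at time $T$, both $y\in\mathcal D$ and $\xi_y(y+z)=\zeta_z$ for $0<|z|\leq L$.
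\end{lem}

\begin{proof}
A mark close enough to $0$ or to $1$ forces the new spin, whatever the neighbours are. If $y=0$, force the spins of $B(0,L)\setminus\{0\}$ to the required values. If $y=e_i$, first force the neighbours of $y$ other than $0$ to $+1$. Then let $y$ ring with a mark between the two values of $p_y$, which are distinct because $\beta>0$. Finally, force the spins of $B(y,L)\setminus\{y\}$. In both cases, require that no other ring occurs in $B(y,L)$ before time $T$.
\end{proof}

\section{Asymptotics of time correlations}\label{sec:time}

On $C(\Omega)$ we use the inner product $(\varphi,\varphi')=\mu\bigl(p_0(1-p_0)\varphi\overline{\varphi'}\bigr)$. It is positive definite because $\mu$ has full support. The Dirichlet form of the dynamics is $\mathcal E(f,g)=\sum_y\mu\bigl(p_y(1-p_y)\nabla_yf\,\overline{\nabla_yg}\bigr)$, so that
\[
(D_kf,D_kg)=\sum_xe^{ik\cdot x}\mathcal E(f,\tau_xg).
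\]
By \eqref{eq:intertwine} and reversibility, $(\cL_{t,k})_{t\geq0}$ acts as a semigroup of symmetric operators on the uniform closure of $D_k\F$.

\begin{lem}\label{lem:spectral}
There exist $\varepsilon>0$, a ball $\mathcal U\subset\mathbb{R}^d$ centred at $0$, and analytic maps $\omega:\mathcal U\to[\lambda,\lambda+\varepsilon/2]$ and $k\mapsto\psi_k\in\F$, such that
\[
\omega(0)=\lambda,\qquad\omega(k)\geq\lambda+c|k|^2,\qquad\min\psi_0>0,
\]
and, for all local $f$, all $t\geq0$ and all $k\in\mathcal U$,
\begin{equation}\label{eq:near}
\bigl\|D_kP_tf-e^{-\omega(k)t}\ell_k(f)\,\psi_k\bigr\|_\infty\leq Ce^{-(\lambda+\varepsilon)t}\|D_kf\| .
\end{equation}
Here $\ell_k$ is linear, $\ell_k(\sigma_0)=1$ and $|\ell_k(f)|\leq C\|D_kf\|$. Furthermore, for every neighbourhood of $0$ there exist $C',\varepsilon'>0$ such that, for all $k\in[-\pi,\pi]^d$ outside it,
\begin{equation}\label{eq:far}
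\|D_kP_tf\|_\infty\leq C'e^{-(\lambda+\varepsilon')t}\|D_kf\| .
\end{equation}
\end{lem}

\begin{proof}
Put $\rho=e^{-\lambda T}$. We use Hennion's theorem \cite{He} in the following form. Suppose that the unit ball of a Banach space is relatively compact for a weaker norm $\|\cdot\|_\infty$, and that a bounded operator satisfies $\|\cL^j\varphi\|\leq\theta^j\|\varphi\|+C_j\|\varphi\|_\infty$ for all $j$. Then its essential spectral radius is at most $\theta$. By iterating \eqref{eq:LY}, we may apply this to $\cL_k$ for real $k$, with $\theta=\rho^{3/2}$.

\step{1} \emph{The leading eigenfunction.}
By \eqref{eq:intertwine}, $\cL_0^j1=\frac12D_0P_{jT}\sigma_0$. The supremum of this function lies between $\max_x\gamma_{jT}(x)$ and $\Gamma_{jT}$, and so equals $\rho^{j+o(j)}$. Since $|\cL_k^j\varphi|\leq\|\varphi\|_\infty\cL_0^j1$, all eigenvalues of $\cL_k$ have modulus at most $\rho$. Consequently $\cL_k$ has spectral radius at most $\rho$, with equality for $k=0$.

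The resolvent of $\cL_0$ thus has a pole on $\{|z|=\rho\}$. For $|z|>\rho$ we have $|(z-\cL_0)^{-1}\varphi|\leq\|\varphi\|_\infty(|z|-\cL_0)^{-1}1$, so $\rho$ itself is a pole of $(z-\cL_0)^{-1}1$. The leading Laurent coefficient is a nonzero function $\psi\geq0$ with $\cL_0\psi=\rho\psi$. Functions in the range of $\cL_k$ do not depend on the spin at the origin. By Lemma~\ref{lem:irred} and continuity, $\psi>0$ everywhere.

\step{2} \emph{The peripheral spectrum.}
There is a probability kernel $Q(\eta;dy,d\xi)$ from $\Omega$ to $\Z^d\times\Omega$ such that
\begin{equation}\label{eq:Q}
\frac{\cL_k(\psi u)(\eta)}{\rho\,\psi(\eta)}=\int e^{-ik\cdot y}u(\xi)\,Q(\eta;dy,d\xi).
\end{equation}
Let $O$ be a nonempty cylinder set not involving the origin, and let $y\in\{0,e_1,\dots,e_d\}$. By Lemma~\ref{lem:irred}, $Q(\eta;\{y\}\times O)$ is bounded below uniformly in $\eta$.

Suppose that $\cL_k(\psi u)=z\rho\,\psi u$, with $|z|=1$ and $u\neq0$. Let $\eta$ maximize $|u|$. Then \eqref{eq:Q} forces $e^{-ik\cdot y}u(\xi)=zu(\eta)$ almost surely under $Q(\eta;\cdot)$. Taking $y=0$, we see that $u$ is constant and $z=1$. Taking $y=e_i$, we see that $k=0$. Also, \eqref{eq:Q} shows that the powers of $\cL_0/\rho$ are bounded on $C(\Omega)$, which excludes Jordan blocks at $\rho$.

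Thus $\rho$ is a simple eigenvalue of $\cL_0$, and the rest of its spectrum lies in a strictly smaller disc. For $k\neq0$, the whole spectrum of $\cL_k$ lies in a strictly smaller disc. In the latter case $\|\cL_k^j\|<\rho^j$ for some $j$, and this persists near $k$. Compactness and \eqref{eq:intertwine} give \eqref{eq:far}.

\step{3} \emph{Small momenta.}
By analytic perturbation theory \cite[Chapter VII]{Ka}, for small $k$ we can write
\[
\cL_k^j=\rho(k)^j\,\Pi_k+O\bigl(e^{-(\lambda+\varepsilon)Tj}\bigr),
\]
where the eigenvalue $\rho(k)$ and the rank-one projection $\Pi_k$ are analytic in $k$. Define $\psi_k=\Pi_k2$, and define $\ell_k$ by $\Pi_kD_kf=\ell_k(f)\psi_k$. Since $2\geq c\psi$, we have $\psi_0\geq c\psi>0$.

For small real $k$, the function $\psi_k$ is the limit of $\rho(k)^{-j}D_kP_{jT}\sigma_0$. Hence $\cL_{t,k}\psi_k=\Pi_kD_kP_t\sigma_0$ is a multiple of $\psi_k$. The multiplier is real by symmetry. It is multiplicative and locally bounded in $t$, and equals $\rho(k)\neq0$ at $t=T$. It is therefore $e^{-\omega(k)t}$, where $\omega(k)=-T^{-1}\log\rho(k)$ is real. We obtain \eqref{eq:near} by applying $\cL_{t-jT,k}$ to $\cL_k^jD_kf$, with $j=\lfloor t/T\rfloor$.

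\step{4} \emph{Non-degeneracy.}
Write $u_k=\psi_k/\psi_0=1+k\cdot w+O(|k|^2)$, where $w:\Omega\to\mathbb{C}^d$ is continuous. Let $\eta$ maximize $|u_k|$. Let $Z,Z'$ be independent copies of $e^{-ik\cdot y}u_k(\xi)$ under $Q(\eta;\cdot)$. Then
\[
e^{-2(\omega(k)-\lambda)T}\|u_k\|_\infty^2=|\E Z|^2\leq\|u_k\|^2_\infty-\tfrac12\E|Z-Z'|^2 .
\]
Fix a cylinder $O$ on which every coordinate of $w$ oscillates by at most $1/(2d)$, and choose $i$ with $|k_i|=|k|$. With probability bounded below, $Z$ comes from $\{0\}\times O$ and $Z'$ from $\{e_i\}\times O$. In that case $|Z-Z'|\geq|k|/2-O(|k|^2)$. Hence $\omega(k)\geq\lambda+c|k|^2$ for small $k$.
\end{proof}

The identity $\Cov_\mu(f,g)=\int_0^\infty\mathcal E(P_uf,g)\,du$ gives
\begin{equation}\label{eq:cov}
\Cov_\mu(f,\sigma_x)=2\int_0^\infty\mu\bigl(p_x(1-p_x)\nabla_xP_uf\bigr)\,du .
\end{equation}
In particular, $\sum_x(1+|x|)|\Cov_\mu(f,\sigma_x)|\leq C|f|_1$. Set $\alpha(k)=(\psi_k,2)/\omega(k)$ and $\alpha=\alpha(0)>0$. By \eqref{eq:cov} and \eqref{eq:near}, for local $f$ and $k\in\mathcal U$,
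\begin{equation}\label{eq:covk}
\sum_xe^{ik\cdot x}\Cov_\mu(P_tf,\sigma_x)=\alpha(k)\ell_k(f)e^{-\omega(k)t}+O\bigl(e^{-(\lambda+\varepsilon)t}\|D_kf\|\bigr).
\end{equation}
For $f=\sigma_0$ this reads
\begin{equation}\label{eq:Shat}
\widehat S_t(k):=\sum_xe^{ik\cdot x}S_t(x)=\alpha(k)e^{-\omega(k)t}+O\bigl(e^{-(\lambda+\varepsilon)t}\bigr).
\end{equation}
The function $\widehat S_t$ is real and invariant under the lattice symmetries, so the same is true of $\alpha(\cdot)$ and $\omega$. We shrink $\mathcal U$ so that $\alpha(k)\geq\alpha/2$ on it. By symmetry and Lemma~\ref{lem:spectral}, $\omega(k)=\lambda+\frac12\varkappa|k|_2^2+O(|k|^4)$ for some $\varkappa>0$.

\begin{proof}[Proof of Theorem~\ref{thm:relax}]
The formula for $\sum_xS_t(x)$ is \eqref{eq:Shat} at $k=0$. The formula for $S_t(x)$ follows by Fourier inversion. Indeed, momenta outside $\mathcal U$ are controlled by \eqref{eq:cov} and \eqref{eq:far}, while inside $\mathcal U$ one rescales $k$ by $\sqrt t$ and uses dominated convergence. The asymptotics of $S_t(0)$ show that the spectral gap is at most $\lambda$. It is at least $\lambda$ because $\Var_\mu(P_tf)\leq e^{-2\lambda t+o(t)}$ for every local $f$.

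Let $\zeta$ have law $\mu$. Obtain $\zeta^\theta$ from it by setting each spin to $+1$, independently with probability $\theta$. Differentiation in $\theta$ and translation invariance give, for $g\in\F$,
\[
g(+)-\mu(g)=\int_0^1\sum_x\E\bigl[\mathbf 1_{\{\zeta_x=-1\}}\nabla_xg(\zeta^\theta)\bigr]d\theta
=\int_0^1\E\bigl[\mathbf 1_{\{\zeta_0=-1\}}D_0g(\zeta^\theta)\bigr]d\theta .
\]
Take $g=P_t\sigma_0$ and use \eqref{eq:near}. This proves the claim for $M_t^+$, with
\[
a_+=\int_0^1\E\bigl[\mathbf 1_{\{\zeta_0=-1\}}\psi_0(\zeta^\theta)\bigr]d\theta>0 .
\]
The argument for $M^-_t$ is the same, with the signs exchanged.
\end{proof}

We shall also need to know that, to leading order, the magnetization profile determines the expectation of every local function. Fix a smooth even function $\chi$ with values in $[0,1]$, supported in $\mathcal U$ and equal to $1$ near $0$. Define $J:\Z^d\to\mathbb{R}$ by
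\[
\sum_xJ(x)e^{ik\cdot x}=\chi(k)/\alpha(k).
\]
The function $J$ is even and decays faster than any power.

\begin{lem}\label{lem:expansion}
Let $t=u+v$ with $u,v\geq t/3$. Let $\eta\in\Omega$, and put $b=J*M^\eta_v$. If $f$ depends only on the spins in a ball of radius $L\geq1$, then
\[
\Bigl|P_tf(\eta)-\mu(f)-\sum_xb_x\Cov_\mu(f,P_u\sigma_x)\Bigr|\leq CL^{2d+1}\|f\|_\infty\,e^{-(\lambda+\varepsilon)t}.
\]
\end{lem}

\begin{proof}
We may assume that the ball is centred at $0$ and that $\|f\|_\infty=1$. Put
\[
\tilde f=\sum_{x,y}J(y-x)\Cov_\mu(P_uf,\sigma_x)\,\sigma_y,\qquad g=P_tf-P_v\tilde f .
\]
By reversibility, the quantity to be bounded is $|g(\eta)-\mu(g)|$, which is at most $\sum_x\delta_xg$. We have
\[
D_kg=D_kP_tf-\frac{\chi(k)}{\alpha(k)}\Bigl(\sum_xe^{ik\cdot x}\Cov_\mu(P_uf,\sigma_x)\Bigr)D_kP_v\sigma_0 .
\]
By \eqref{eq:near} and \eqref{eq:covk}, the second term has the same leading part as $\chi(k)D_kP_tf$. The remaining piece $(1-\chi(k))D_kP_tf$ is controlled by \eqref{eq:far}. Thus $\|D_kg\|_\infty\leq CL^{2d+1}e^{-(\lambda+c)t}$ for all $k$. By Fourier inversion, every $\delta_xg$ satisfies the same bound.

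On the other hand $|\tilde f|_1\leq C|P_uf|_1$, so $|g|_1\leq CL^{d+1}e^{-\lambda t+o(t)}$. Splitting the sum at $|x|=N\geq1$, we get
\[
\sum_x\delta_xg\leq CL^{2d+1}\bigl(N^de^{-(\lambda+c)t}+N^{-1}e^{-\lambda t+o(t)}\bigr).
\]
It remains to choose $N=e^{ct/(d+1)}$.
\end{proof}

\section{Asymptotics of the distance to equilibrium}\label{sec:distance}

For a real function $G$, let $\mu_n^G$ be the probability measure proportional to $e^G\mu_n$. We shall show that $\nu^\eta_{n,t}$ is close to such a measure. Approximation by a tilted equilibrium measure was used by Lacoin \cite{La} to find the profile of the exclusion process on the circle. The passage from local to global estimates, in Lemma~\ref{lem:sparse}, is the update support argument of Lubetzky and Sly \cite{LS13}. The difference is that we compare the dynamics with a tilted measure rather than with equilibrium, so that the time lost in that argument does not affect the result.

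A quantity is called \emph{negligible} if it is $O(n^{-j})$ for every $j$. A set is \emph{small} if its diameter is bounded by a fixed power of $\log n$. A random field is \emph{$\varrho$-dependent} if its restrictions to any two sets at distance more than $\varrho$ are independent. Put
\[
t_*=\lceil\log^2n\rceil,\qquad R=15d\,t_* .
\]
For $t\leq t_*$, set $\widehat X^\eta_t(x)=X^\eta_t(x)$ if $r_x<R$, and $\widehat X^\eta_t(x)=1$ otherwise. This is a function of $\eta$ and of the clocks in $B(x,R)$, and it is the same function on a large torus and on $\Z^d$. It differs from $X_t^\eta(x)$ with negligible probability.

Thus, up to time $t_*$, marginals on a small set change by a negligible amount when we pass between $\Z^d$, $\T_n$, and any torus which contains a copy of the $2R$-neighbourhood of that set. Since $m_{t_*}$ is negligible, the same holds for the equilibrium measures.

We write $P^n_t$ for the semigroup on $\T_n$. Inequality \eqref{eq:lip} holds on $\T_n$ as well, and the corresponding sums satisfy
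\begin{equation}\label{eq:Gamman}
\Gamma^n_t\leq Ce^{-ct}
\end{equation}
for all large $n$ and all $t$. Indeed, $\Gamma^n_t$ is submultiplicative. By \eqref{eq:speed} it converges to $\Gamma_t$ locally uniformly in $t$, so it is at most $1/2$ at some fixed time.

\subsection*{Densities on a small torus}
The next lemma plays the role which the logarithmic Sobolev inequality has in \cite{LS13}. It uses no spatial mixing beyond \eqref{eq:ergodic}.

\begin{lem}\label{lem:ultra}
For all large $r$ there exists $u_r\leq C(\log r)^{d+2}$ such that
\[
\|P^r_{u_r}\|_{L^1(\mu_r)\to L^\infty(\mu_r)}\leq\exp\bigl(C(\log r)^{d+1}\bigr).
\]
\end{lem}

\begin{proof}
Let $u$ be a large multiple of $\log r$, and let $L=\lceil15du\rceil$. Call $x$ unsettled if, at time $u$, it is active or $r_x\geq L$. This event depends on the clocks in $B(x,L)$, and has probability at most $e^{-1}r^{-d}$. Put $V=(4L+1)^d$. If more than $jV$ sites are unsettled, then $j+1$ of them are at mutual distances larger than $2L$. This has probability at most $e^{-(j+1)}$.

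The process $X^\eta_u$ agrees with a stationary copy at all other sites. By finite energy, the configurations within Hamming distance $jV$ of a set $E$ have $\mu_r$-measure at most $e^{jW}\mu_r(E)$, where $W=V\log(Cr^d)$. Hence
\[
\PP(X^\eta_u\in E)\leq e^{-(j+1)}+e^{jW}\mu_r(E).
\]
With $\theta=1/(2W)$ and $j=\lfloor\theta\log(1/\mu_r(E))\rfloor$, the right-hand side is at most $2\mu_r(E)^\theta$.

Let $\phi$ be the density of $X^\eta_u$ with respect to $\mu_r$. Taking $E=\{\phi>y\}$ gives $\PP(\phi(X_u^\eta)>y)\leq2y^{-\theta}$, and therefore $\mu_r(\phi^{q})\leq3$ for $q=1+\theta/2$. By reversibility and convexity, $\|P^r_u\|_{1\to q}\leq3$. Riesz--Thorin interpolation with $\|P^r_u\|_{\infty\to\infty}=1$ yields $\|P^r_u\|_{p\to pq}\leq3$ for every $p\geq1$.

For $N=\lceil2/\theta\rceil$ we have $q^N\geq2$, so $\|P^r_{Nu}\|_{1\to2}\leq3^N$. By duality, $\|P^r_{2Nu}\|_{1\to\infty}\leq9^N$. Since $N\leq C(\log r)^{d+1}$, we may take $u_r=2Nu$.
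\end{proof}

\subsection*{Weak tilts of the equilibrium measure}
A \emph{weak potential} is a sequence of real functions $G=\sum_{x\in\T_n}g_x$ such that $g_x$ depends only on the spins in $B(x,2R)$ and $\max_x\|g_x\|_\infty\leq n^{-d/2+o(1)}$. The variance of $G$ is allowed to diverge.

\begin{lem}\label{lem:tilt}
If $G$ is a weak potential and $0\leq s\leq t_*$, then
\begin{gather}
\log\mu_n(e^G)=\mu_n(G)+\tfrac12\Var_{\mu_n}(G)+o(1),\label{eq:mgf}\\
\bigl\|\mu_n^GP^n_s-\mu_n^{P^n_sG}\bigr\|_{\TV}\to0 .\label{eq:transport}
\end{gather}
\end{lem}

\begin{proof}
Let $c_x$ be the flip rate at $x$, and let $\partial_xF$ be the change of $F$ under that flip. For any real function $F$, put
\[
q_u=\sum_xc_x\bigl(e^{\partial_xP^n_uF}-1-\partial_xP^n_uF\bigr),\qquad I=\int_0^sq_{s-u}(X_u)\,du .
\]
The exponential martingale associated with $u\mapsto P^n_{s-u}F(X_u)$ gives
\begin{equation}\label{eq:expmart}
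\E\bigl[e^{F(X_s)-I}\,\big|\,X_0\bigr]=e^{P^n_sF(X_0)} .
\end{equation}
Suppose that $\delta(F):=\max_x\delta_xF\leq1$. Then \eqref{eq:lip} and \eqref{eq:Gamman} show that $0\leq I\leq Cn^d\delta(F)^2$ for every $s$. Letting $s\to\infty$, we obtain
\begin{equation}\label{eq:conc}
\mu_n\bigl(e^{F-\mu_n(F)}\bigr)\leq\exp\bigl(Cn^d\delta(F)^2\bigr).
\end{equation}

Now take $F=G$ and $s\leq t_*$, and let $X$ be stationary. For $u\leq t_*$, the summand of $q_u$ indexed by $x$ is at most $n^{-d+o(1)}$. Up to a negligible error, it depends only on the spins in $B(x,7R)$. Hence $\delta(q_u)\leq n^{-d+o(1)}$. Jensen's inequality in the time variable and \eqref{eq:conc} give
\[
\E\exp\bigl(\pm n^{d-1/5}(I-\E I)\bigr)\leq\exp\bigl(n^{d-2/5+o(1)}\bigr).
\]
It follows that $|I-\E I|\leq n^{-1/10}$, except on an event of probability at most $2\exp(-\frac12n^{d-3/10})$. Both $|G|$ and $I$ are bounded by $n^{d/2+o(1)}$, and $d-3/10>d/2$. Therefore
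\[
\E\bigl|e^{G(X_s)-\E I}-e^{G(X_s)-I}\bigr|=o(1)\,\mu_n(e^{G-\E I}).
\]
Conditioning on $X_0$ and using \eqref{eq:expmart}, we find
\begin{equation}\label{eq:L1}
\bigl\|e^{-\E I}P^n_se^G-e^{P^n_sG}\bigr\|_{L^1(\mu_n)}=o(1)\,\mu_n(e^{G-\E I}).
\end{equation}
By reversibility, the density of $\mu^G_nP^n_s$ is proportional to $P^n_se^G$. This proves \eqref{eq:transport}.

For $s=t_*$, the function $P^n_sG-\mu_n(G)$ is negligible. So \eqref{eq:L1} gives $\log\mu_n(e^G)=\mu_n(G)+\E I+o(1)$. Finally, expanding $q_u$ to second order,
\[
\E I=\int_0^{t_*}\tfrac12\sum_x\mu_n\bigl(c_x(\partial_xP^n_uG)^2\bigr)\,du+o(1)=\tfrac12\Var_{\mu_n}(G)+o(1).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:finite}
Let $G$ be a weak potential, and let $\widehat\mu$ be the law of $\widehat X^+_{t_*}$. There exists a $\varrho$-dependent probability measure $\widetilde\nu$, with $\varrho\leq CR^{d+1}$, such that $\|\widetilde\nu-\mu_n^G\|_{\TV}\to0$ and the following holds, uniformly over small sets $\Lambda$. The marginal $\widetilde\nu_\Lambda$ has density $1+O(n^{-d/2+o(1)})$ with respect to $\widehat\mu_\Lambda$, and
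\begin{equation}\label{eq:firstorder}
\widetilde\nu(f)=\mu_n(f)+\Cov_{\mu_n}(f,G)+O(n^{-d+o(1)})
\end{equation}
for every $f$ which depends on the spins in $\Lambda$ and satisfies $\|f\|_\infty\leq1$.
\end{lem}

\begin{proof}
Let $U_y$ be the marked clock of $y$ during $[0,t_*]$. Let $\widehat\zeta=\widehat X^+_{t_*}$, and let $\zeta$ be the state at time $t_*$ of the process started from an independent sample of $\mu_n$. The variable $\Xi=G(\widehat\zeta)$ is a sum of terms which depend on the clocks in balls of radius $3R$.

Colour $\T_n$ with $(12R+1)^d$ colours, so that distinct sites at distance at most $6R$ receive different colours. Order the sites colour by colour, and set
\[
\Delta_y=\E[\Xi\,|\,U_z,\,z\leq y]-\E[\Xi\,|\,U_z,\,z<y].
\]
Then $|\Delta_y|\leq n^{-d/2+o(1)}$, and $\Delta_y$ has mean zero as a function of $U_y$. Apart from $U_y$, it depends only on the clocks of the \emph{parents} of $y$, that is, of the sites of earlier colours within distance $6R$.

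Define $d\widetilde\PP=\prod_y(1+\Delta_y)\,d\PP$, and let $\widetilde\nu$ be the law of $\widehat\zeta$ under $\widetilde\PP$. Under $\widetilde\PP$, the clocks can be sampled one after the other, each from its parents and an independent random seed. All ancestors of a site lie within distance $6R(12R+1)^d$. This gives the bound on $\varrho$.

Let $\overline\Lambda$ consist of the $R$-neighbourhood of $\Lambda$ and all its ancestors. It is again a small set. Under $\widetilde\PP$, the clocks in $\overline\Lambda$ have density
\begin{equation}\label{eq:localdens}
\prod_{y\in\overline\Lambda}(1+\Delta_y)=1+\sum_{y\in\overline\Lambda}\Delta_y+O(n^{-d+o(1)}).
\end{equation}
This proves the density bound. Since $\E[f(\widehat\zeta)\Delta_y]=0$ for $y\notin\overline\Lambda$, it also gives
\[
\widetilde\nu(f)=\E f(\widehat\zeta)+\Cov\bigl(f(\widehat\zeta),\Xi\bigr)+O(n^{-d+o(1)}).
\]
As $\PP(\widehat\zeta\neq\zeta)$ is negligible, \eqref{eq:firstorder} follows.

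It remains to compare $\widetilde\nu$ with $\mu_n^G$. If $\widehat\zeta_x\neq\zeta_x$, then $x$ is active or $r_x\geq R$ at time $t_*$. This event has negligible probability and depends on the clocks in $B(x,R)$. So $\widetilde\PP(\widehat\zeta\neq\zeta)\to0$, by \eqref{eq:localdens} and a union bound. Next,
\[
\log\frac{d\widetilde\PP}{d\PP}=\Xi-\E\Xi-\frac12\sum_y\Delta_y^2+o(1).
\]
Under $\widetilde\PP$, the sum $\sum_y\Delta_y^2$ has mean $\Var(\Xi)+o(1)$ by \eqref{eq:localdens}, and variance at most $n^{-d+o(1)}$ by finite dependence. In view of \eqref{eq:mgf}, we conclude that
\[
\frac{d\widetilde\PP}{d\PP}=(1+o(1))\,\frac{e^{G(\zeta)}}{\mu_n(e^G)}\qquad\text{in $\widetilde\PP$-probability.}
\]
Both $d\widetilde\PP/d\PP$ and $e^{G(\zeta)}/\mu_n(e^G)$ are probability densities, so their distance in $L^1(\PP)$ tends to zero. Under the second one, $\zeta$ has law $\mu_n^G$.
\end{proof}

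\subsection*{From small sets to the whole torus}
Write $\Hel^2(\nu,\nu')=\sum_\xi(\sqrt{\nu(\xi)}-\sqrt{\nu'(\xi)})^2$. Recall that $\Hel$ is a metric on finite measures, and that $\Hel^2$ is at most the $\ell^1$ distance. For probability measures, $\Hel$ dominates the total variation distance, and $\Hel^2$ is subadditive under products.

\begin{lem}\label{lem:sparse}
Let $\nu,\nu'$ be $\varrho$-dependent probability measures on $\{-1,1\}^{\T_n}$, where $R\leq\varrho\leq(\log n)^C$. Suppose that $\Hel^2(\nu_\Lambda,\nu'_\Lambda)=o(n^{-d})$, uniformly over sets $\Lambda$ of diameter at most $\varrho\log^2n$. Then, for $s=(\log\log n)^2$,
\[
\|\nu P^n_s-\nu'P^n_s\|_{\TV}\to0 .
\]
\end{lem}

\begin{proof}
Consider the clocks in $[0,s]$, and let $\mathcal A=\{x:\ x\text{ active},\ r_x<R\}$. With probability tending to one, all $r_x$ are smaller than $R$. In that case $X^\eta_s$ depends on $\eta$ only through the $R$-neighbourhood of $\mathcal A$.

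Join two points of $\mathcal A$ if their distance is at most $3\varrho$, and put $j=\lceil\log n\rceil$. A cluster of diameter larger than $\frac12\varrho\log^2n$ contains points $x_0,\dots,x_j$ with $6\varrho i\leq|x_i-x_0|\leq6\varrho i+3\varrho$. These points are more than $2R$ apart. The probability that such a cluster exists is thus at most
\[
n^d\bigl((C\varrho\log n)^dm_s\bigr)^{j},
\]
which tends to zero by \eqref{eq:ergodic}.

Fix clocks for which neither exception occurs. The $R$-neighbourhoods $\Lambda_1,\Lambda_2,\dots$ of the clusters have diameter at most $\varrho\log^2n$, and are more than $\varrho$ apart. Both $\nu$ and $\nu'$ factorize over these sets. Hence the total variation distance between the two conditional laws at time $s$ is at most $\bigl(\sum_i\Hel^2(\nu_{\Lambda_i},\nu'_{\Lambda_i})\bigr)^{1/2}=o(1)$. Averaging over the clocks completes the proof.
\end{proof}

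\begin{proof}[Proof of Theorem~\ref{thm:every}]
It is enough to treat an arbitrary sequence $\eta=\eta(n)$. Put
\[
s=(\log\log n)^2,\qquad v=(t-s)/2,\qquad b=J*M^\eta_v .
\]
The function $b$ is periodic. Define
\[
G(\xi)=\sum_{x\in\T_n}b_x\bigl(\E\widehat X^\xi_v(x)-\mu(\sigma_0)\bigr).
\]
By monotonicity, $|M^\xi_v(x)|\leq2m_v=n^{-d/4+o(1)}$ for every $\xi$. Both factors in each summand are therefore at most $n^{-d/4+o(1)}$, and $G$ is a weak potential. Let $\widetilde\nu$ be given by Lemma~\ref{lem:finite}. Let $\widehat\nu$ be the law of $\widehat X^\eta_{2v}$, which is $2R$-dependent and at negligible distance from $\nu^\eta_{n,2v}$.

\step{1} \emph{Comparison on a small set $\Lambda$.}
Let $f$ depend on the spins in $\Lambda$, with $\|f\|_\infty\leq1$. Up to a negligible error,
\[
\Cov_{\mu_n}(f,G)=\sum_{x\in\Z^d}b_x\Cov_\mu(f,P_v\sigma_x).
\]
Indeed, the terms with $x$ within distance $4R$ of $\Lambda$ agree up to negligible errors. The other terms have a negligible sum. On the torus this holds because $\widehat\mu$ is $2R$-dependent, and on $\Z^d$ it follows from \eqref{eq:cov} and $\gamma_u(x)\leq Ce^{-c(u+|x|)}$. Comparing Lemma~\ref{lem:expansion}, at time $2v$, with \eqref{eq:firstorder}, we obtain
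\begin{equation}\label{eq:localTV}
\|\widehat\nu_\Lambda-\widetilde\nu_\Lambda\|_{\TV}\leq n^{-d/2-c}.
\end{equation}

Let $r$ be the integer part of a sufficiently large power of $\log n$. Copy $\eta$, restricted to the $2R$-neighbourhood of $\Lambda$, into $\T_r$, and extend it arbitrarily. On $\T_r$, the total variation distance to equilibrium at time $2v-u_r$ is at most $r^d(m_{2v-u_r}+e^{-R})=n^{-d/2+o(1)}$. By Lemma~\ref{lem:ultra} and reversibility, the density at time $2v$ is then uniformly $1+O(n^{-d/2+o(1)})$.

Let $\varpi$ be the marginal of $\mu_r$ on $\Lambda$. It is at negligible distance from $\widehat\mu_\Lambda$. By the preceding paragraph and Lemma~\ref{lem:finite}, there are functions $\phi,\phi'$, bounded by $n^{-d/2+o(1)}$, such that $\widehat\nu_\Lambda$ and $\widetilde\nu_\Lambda$ are at negligible $\ell^1$ distance from $(1+\phi)\varpi$ and $(1+\phi')\varpi$ respectively. By \eqref{eq:localTV},
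\[
\Hel^2\bigl((1+\phi)\varpi,(1+\phi')\varpi\bigr)\leq\|\phi-\phi'\|_\infty\,\varpi(|\phi-\phi'|)\leq n^{-d-c+o(1)}.
\]
Hence $\Hel^2(\widehat\nu_\Lambda,\widetilde\nu_\Lambda)=o(n^{-d})$, uniformly in $\Lambda$.

\step{2} \emph{Comparison on the torus.}
Let $H=P^n_sG$. Lemmas~\ref{lem:sparse} and~\ref{lem:finite}, followed by \eqref{eq:transport}, give
\[
\|\nu^\eta_{n,t}-\mu_n^H\|_{\TV}\to0 .
\]
The function $H$ is negligibly close to $\xi\mapsto\E G(\widehat X^\xi_s)$, which is a weak potential. So \eqref{eq:mgf} applies to $\theta H$ for every fixed real $\theta$.

Put $A^2=\Var_{\mu_n}(H)$. Along a subsequence on which $A$ converges, $H-\mu_n(H)$ converges to a centred Gaussian variable, together with all its exponential moments. With $N$ standard normal, this gives
\[
\|\mu_n^H-\mu_n\|_{\TV}=\tfrac12\E\bigl|e^{AN-A^2/2}-1\bigr|+o(1)=\erf(A/\sqrt8)+o(1).
\]
The same formula holds if $A\to\infty$. Indeed, the Hellinger affinity of the two measures is $\mu_n(e^{H/2})\mu_n(e^H)^{-1/2}=e^{-A^2/8+o(1)}$, which then tends to zero.

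\step{3} \emph{The variance.}
Let $u=v+s$, so that $u+v=t$. Below, $\widehat M$ is the discrete Fourier transform of $M^\eta_v$ on $\T_n$, and $k$ runs over the dual torus. Up to a constant and a negligible error, $H=\sum_xb_xP^n_u\sigma_x$. Passing to $\Z^d$ as in Step~1, and using Parseval's identity,
\[
A^2=n^{-d}\sum_k\frac{\chi(k)^2}{\alpha(k)^2}\,\widehat S_{2u}(k)\,|\widehat M(k)|^2+o(1).
\]
Lemma~\ref{lem:expansion}, applied to single spins, gives $M^\eta_t=S_u*b+O(n^{-d/2-c})$. Therefore
\[
\sum_{x\in\T_n}M^\eta_t(x)^2=n^{-d}\sum_k\frac{\chi(k)^2}{\alpha(k)^2}\,\widehat S_u(k)^2\,|\widehat M(k)|^2+o(1).
\]
Now $e^{-2\lambda u}n^{-d}\sum_k|\widehat M(k)|^2\leq n^{o(1)}$. Hence the error term of \eqref{eq:Shat} contributes $o(1)$ to both sums, and so do the momenta outside any fixed neighbourhood of $0$. The leading terms of $\widehat S_u(k)^2$ and $\widehat S_{2u}(k)$ have ratio $\alpha(k)$, which is continuous at $0$. Thus
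\[
A^2=\frac{1+o(1)}{\alpha}\sum_{x\in\T_n}M_t^\eta(x)^2+o(1),
\]
and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile} and Remark~\ref{rem:typical}]
By monotonicity, $M^-_t(0)\leq M_t^\eta(x)\leq M^+_t(0)$. The function $F(\eta)=\sum_{x\in\T_n}M^\eta_t(x)^2$ is therefore maximal at a constant configuration. For $t=t_n+s$, Theorem~\ref{thm:relax} shows that its maximum tends to $\max(a_+,a_-)^2e^{-2\lambda s}$. Theorem~\ref{thm:every} now gives Theorem~\ref{thm:profile}.

For $t$ as in Remark~\ref{rem:typical}, we have $\mu_n(F)=n^dS_{2t}(0)+o(1)$, which tends to $\alpha e^{-2\lambda s}$. Since $\delta(F)\leq n^{-d+o(1)}$, the bound \eqref{eq:conc}, applied to $\pm n^{d/4}F$, shows that $F-\mu_n(F)\to0$ in probability. We conclude by Theorem~\ref{thm:every} again.
\end{proof}

\section{Relation to the quasi-particle picture}\label{sec:particles}

The negative of the generator can be regarded as the Hamiltonian of a lattice quantum system, with $\widehat S_t(k)$ as its two-point function at momentum $k$ and imaginary time $t$. For small $\beta$, Minlos \cite{Mi} constructed a one-particle subspace for this Hamiltonian. For transfer matrices, the link between Ornstein--Zernike theory and one-particle poles is explained in \cite[Section~5]{CIV04}. Integrating \eqref{eq:Shat} in time gives the corresponding statement for the dynamics.

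\begin{thm}
Assume \eqref{eq:regime}. There exists $\varepsilon>0$ such that, for all sufficiently small real $k$, the function
\[
z\mapsto\int_0^\infty e^{zt}\,\widehat S_t(k)\,dt
\]
extends meromorphically to $\{\operatorname{Re}z<\lambda+\varepsilon\}$. Its only singularity there is a simple pole at $\omega(k)$. The function $\omega$ is real analytic, $\omega(0)=\lambda$, and $\operatorname{Hess}\omega(0)=\varkappa\,\mathrm{Id}$ with $\varkappa>0$.
\end{thm}

In these terms, $\alpha$ is the weight of the one-particle state in the spectral measure of the magnetization. It is this weight that normalizes the cutoff profile, rather than the total mass $\sum_xS_0(x)$, which is the static susceptibility.

The two coincide when $d=1$ and $h=0$, because linear functions of the spins then form an invariant subspace \cite{Gl}. In that case $\omega(k)=1-\tanh(2\beta)\cos k$, $a_\pm=1$ and $\alpha=e^{2\beta}$, so the profile is $\erf(e^{-\beta-\lambda s}/\sqrt8)$. As $\beta\to0$, this tends to the profile of the random walk on the hypercube, found by Diaconis, Graham and Morrison \cite{DGM}.

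\end{document}
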